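# Energy preserving boundary conditions on Lipschitz domains: maximal regularity in the sharp range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bothe, Köhne and Prüss studied maximal regularity for the Stokes system with energy preserving boundary conditions on $C^{2,1}$ domains. We treat bounded Lipschitz domains, measurable viscosity, and a class of conditions that includes no-slip, slip, stress-free and mixed conditions. For $|1/q-1/2|<1/n$ we prove that maximal $L^p$–$L^q$ regularity holds if and only if the associated Leray projection is bounded on $L^q$. This gives the optimal range of $q$ in dimensions $n\le5$, and in dimensions $n\le 9$ for the classical no-slip problem. For the stress-free condition on $C^1$ domains we obtain all $1<q<\infty$. In three dimensions we solve the Navier–Stokes equations with data in the critical space $L^3$.

## 1. Introduction

Let $Du$ and $Ru$ be the symmetric and antisymmetric parts of $\nabla u$, let $S=2\mu Du-\pi I$, and let $\nu$ be the outer normal. The energy preserving conditions of [BKP] are:

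- (B1a) $u=0$ (no slip);
- (B1b) $u\cdot\nu=0$, $(S\nu)_{\tan}=0$ (perfect slip);
- (B2a) $u_{\tan}=0$, $S\nu\cdot\nu=0$ (outflow);
- (B2b) $S\nu=0$ (stress-free);
- the vorticity and pressure variants (B1c) $u\cdot\nu=0$, $(Ru)\nu=0$; (B2c) $u_{\tan}=0$, $\pi=0$; and (B2d) $(Ru)\nu=0$, $\pi=0$.

The main theorems of [BKP] assume constant viscosity and a $C^{2,1}$ boundary. They assert maximal $L^p$-regularity, and local solvability of the Navier–Stokes equations for data in $W^{2-2/p}_p$, $p>n+2$. The maximal regularity assertion is false for (B2d), as we show in Section 9.

### Best previous results

*Smooth domains.* Prüss [P] proved a bounded $H^\infty$-calculus for several of these conditions on $C^{2,1}$ domains. Shibata [Sb] treated (B2b) on $W^{2-1/r}_r$ domains with $r>n$.

*No slip, constant viscosity.* On Lipschitz domains, Shen [S12] proved resolvent estimates for
$$|1/q-1/2|<\tfrac1{2n}+\varepsilon.\tag{1}$$
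Maximal regularity and the $H^\infty$-calculus in this range are due to Kunstmann and Weis [KW], and to Gabel and Tolksdorf [GT] for $n=2$. The $L^3$ Navier–Stokes theory is in [T18]. All $q$ are allowed on $C^{1,\alpha}$ domains [BG] and on $C^1$ domains [GS, Li]. For solenoidal forces on three-dimensional Lipschitz domains, Shen [S26] recently proved resolvent estimates for $3/2-\varepsilon<q\le\infty$. He records that (1) remains the best known range for $n\ge4$.

*Stress-free conditions.* On Lipschitz domains there is an $L^2$ theory [MMW]. On convex domains, Tolksdorf [T20] and Kunstmann and Tolksdorf [KT] treat $|1/q-1/2|<1/n$ for the condition $(\nabla u+\gamma\nabla u^T)\nu=\pi\nu$ with $-1<\gamma<\sqrt2-1$. This excludes the physical value $\gamma=1$. The Lipschitz case is left open in [T20].

*Other cases.* For the steady slip problem on irregular domains see [BS]. For (B1c) on Lipschitz domains see [MM]. Measurable coefficients have been treated on $\mathbb R^n$; see [H] and its references.

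### What is new

To my knowledge, the following results are new.

1. Maximal $L^p$–$L^q$ regularity and the $H^\infty$-calculus, with $q\ne2$, on arbitrary Lipschitz domains for slip, stress-free and mixed conditions, with measurable viscosity.
2. An improvement of (1) in every dimension $n\ge4$. For arbitrary forces it is optimal when $n\le9$.
3. The full range $1<q<\infty$ for (B2b) on $C^1$ domains, and for (B1b) and (B2a) on $C^{1,\alpha}$ domains with $\alpha>1/2$.
4. Local Navier–Stokes well-posedness in $L^3$ on Lipschitz domains for slip and stress-free conditions.

On rough domains $W^{2,q}$ estimates fail in general. As usual there, maximal regularity means control of $\partial_tu$ and $\operatorname{div}S$. We consider bounded domains with zero divergence and homogeneous boundary data. We do not treat the two conditions of [BKP] that are not energy preserving.

The main step is Proposition 10. At scales larger than $|\lambda|^{-1/2}$, a local solution of the resolvent problem is close in $L^2$ to a potential flow, whatever the tangential boundary condition is.

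## 2. Setting and results

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain with boundary $\Gamma$. Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$, and put
$$\|v\|_{(r)}=\|v\|+r\|\nabla v\|.$$
A function is *supported in* a ball if it vanishes outside a compact subset of that ball. It need not vanish on $\Gamma$.

**The form.** Let
$$a(u,v)=\int_\Omega \mathbb A\nabla u:\overline{\nabla v}+\int_\Gamma\kappa u\cdot\bar v .$$
The tensor $\mathbb A(x)$ and the matrix $\kappa(x)$ are real, symmetric, bounded and measurable. We assume $\mathbb A\xi:\xi\ge\mu_0|\xi+\xi^T|^2$ for real matrices $\xi$, with $\mu_0>0$. The Newtonian case is $\mathbb A\nabla u=2\mu(x)Du$, and $\kappa$ allows Navier friction.

The trace inequality in $W^{1,1}$ and Korn's inequality give, for some $c_0\ge1$,
$$|a(u,v)|\le C\int_\Omega(|u|+|\nabla u|)(|v|+|\nabla v|),\qquad a(v,v)+c_0\|v\|^2\ge c\|\nabla v\|^2+\|v\|^2.\tag{2}$$

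**The boundary condition.** Let $V$ be a closed subspace with $H^1_0\subset V\subset H^1(\Omega;\mathbb C^n)$. Assume that it is invariant under conjugation and under multiplication by Lipschitz functions.

The *permeable part* $\Gamma_o$ is the smallest closed subset of $\Gamma$ such that every $v\in V$ has $v\cdot\nu=0$ a.e. on $\Gamma\setminus\Gamma_o$. We assume:

**(O)** For all $x\in\Gamma_o$ and $0<r\le1$ there is $v\in V$, supported in $B(x,r)$, with $\int_\Gamma v\cdot\nu=r^{n-1}$ and $\|v\|_{(r)}\le Cr^{n/2}$.

This covers the following cases.

- For (B1a), (B1b) and any measurable mixture of the two, $\Gamma_o=\emptyset$ and (O) is void.
- For (B2b), $V=H^1$. Take $v=\zeta e$, with $\zeta$ a bump function and $e$ a constant vector transversal to $\Gamma$.
- The same choice works if (B2b) is imposed on a relatively open set $O\subset\Gamma$, and slip or no slip elsewhere. We only need every surface ball centred in $\overline O$ to contain a surface ball of comparable radius lying in $O$.
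- For (B2a), let $\Gamma\in C^{1,\alpha}$ with $1/2<\alpha<1$. The matrix $\nu\otimes\nu$ has a Hölder continuous Whitney extension $\Pi$ with $|\nabla\Pi|\le C\operatorname{dist}(\cdot,\Gamma)^{\alpha-1}$. Hence
$$\int_{\Omega\cap B(x,r)}|\nabla\Pi|^2\le Cr^{n-2+2\alpha},\tag{3}$$
and a multiple of $\zeta\,\Pi\,\nu(x)$ satisfies (O).
- On $C^2$ domains with constant viscosity, (B1c) and (B2c) are (B1b) and (B2a) with a curvature term $\kappa$.

We call the problem **regular** if $\Gamma\in C^1$, $\mathbb A\in C(\overline\Omega)$, and $V=\{v\in H^1:\Pi v=v\text{ on }\Gamma\}$, where on each component of $\Gamma$ one of the following holds:

- $\Pi=0$ or $\Pi=I$;
- the component is $C^{1,\alpha}$ with $\alpha>1/2$, and $\Pi=I-\nu\otimes\nu$ or $\Pi=\nu\otimes\nu$.

**The operator.** Let $V_\sigma=\{v\in V:\operatorname{div}v=0\}$ and let $H$ be its closure in $L^2$. Let $P$ be the orthogonal projection onto $H$. The Stokes operator $A$ is the self-adjoint operator in $H$ defined by $a|_{V_\sigma}$.

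By Lemma 5(b) below, each $u\in D(A)$ has a pressure $\pi$ such that $(Au,v)=a(u,v)-(\pi,\operatorname{div}v)$ for all $v\in V$. Thus $Au=-\operatorname{div}(\mathbb A\nabla u-\pi I)$, and the stress conditions hold weakly.

Put $\Sigma_\omega=\{z\neq0:|\arg z|<\omega\}$.

**Theorem 1.** *Let $1<q<\infty$ and assume one of the following.*

- **(L)** $|1/q-1/2|<1/n$.
- **(D)** *$V=H^1_0$, $a(u,v)=(\nabla u,\nabla v)$, and $|1/q-1/2|<\frac3{2n}+\varepsilon$, for a suitable $\varepsilon=\varepsilon(\Omega)>0$.*
- **(R)** *The problem is regular.*

*Then the following are equivalent. The estimates are required for all square integrable data with finite right-hand side.*

1. $\|Pf\|_q\le C\|f\|_q$.
2. *For each $\omega<\pi$, $\ \|\lambda(\lambda+A)^{-1}Pf\|_q\le C\|f\|_q$ for all $\lambda\in c_0+\Sigma_\omega$.*
3. *For all $1<p<\infty$ and $T<\infty$, the solution of $u'+Au=Pf$, $u(0)=0$, satisfies*
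$$\|u'\|_{L^p(0,T;L^q)}+\|Au\|_{L^p(0,T;L^q)}\le C\|f\|_{L^p(0,T;L^q)}.$$
4. *For each $\vartheta\in(0,\pi)$, $\ \|m(c_0+A)Pf\|_q\le C\|m\|_\infty\|f\|_q$ for all $m\in H^\infty(\Sigma_\vartheta)$.*

In this case $A$ has a realization $A_q$ on $X_q=PL^q$. By standard trace theory, statement 3 extends to initial values in $(X_q,D(A_q))_{1-1/p,p}$.

**Corollary 2.** *Statements 1–4 always hold for $q$ near $2$. If $\Gamma_o$ is a union of components of $\Gamma$, possibly empty, they hold in the following ranges, with $\varepsilon=\varepsilon(\Omega)>0$.*

| Assumptions | Range |
|---|---|
| Lipschitz, $n=2$ | $4/3-\varepsilon<q<4+\varepsilon$ |
| Lipschitz, $3\le n\le5$ | $3/2-\varepsilon<q<3+\varepsilon$ |
| Lipschitz, no slip, constant viscosity, $3\le n\le9$ | $3/2-\varepsilon<q<3+\varepsilon$ |
| Lipschitz, $n\ge6$ | $\frac{2n}{n+2}<q<\frac{2n}{n-2}$ |
| Lipschitz, no slip, constant viscosity, $n\ge10$ | $\frac{2n}{n+3}-\varepsilon<q<\frac{2n}{n-3}+\varepsilon$ |
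| regular problem, $n\ge2$ | $1<q<\infty$ |

*The first three ranges are optimal in the class of Lipschitz domains.*

For the nonlinear problem let $n=3$. Let $Y_T$ be the Banach space of all $w\in C((0,T];V_\sigma)$ with $t^{-1/4}\|w(t)\|_{(\sqrt t)}\to0$ as $t\to0$. Its norm is the supremum of this quantity.

**Theorem 3.** *Let $n=3$ and let $P$ be bounded on $L^3$. This holds on every bounded Lipschitz domain if $\Gamma_o$ is a union of components of $\Gamma$. Let $u_0\in X_3$ and $f\in L^p(0,1;L^{3/2})$ with $4<p<\infty$. Then for some $T>0$ the equation*
$$u(t)=e^{-tA}u_0+\int_0^te^{-(t-s)A}P(f-u\cdot\nabla u)(s)\,ds$$
*has a unique solution with $u-e^{-tA}u_0\in Y_T$. The solution lies in $C([0,T];L^3)$ and depends continuously on the data. Moreover $u',\,A_{3/2}u\in L^p(\delta,T;L^{3/2})$ for every $\delta>0$.*

## 3. Tools

Functions and their gradients are extended by zero outside $\Omega$. For a ball $B$ of radius $r$ put
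$$\|g\|_B=\|g\|_{L^2(B)},\qquad \langle g\rangle_{s,B}=\Big(|B|^{-1}\int_B|g|^s\Big)^{1/s}.$$
The symbol $B^*$ denotes a concentric ball $\Lambda B$ with $\Lambda$ a sufficiently large constant. Like the constants in $\lesssim$, the factor $\Lambda$ may increase from one statement to the next. These constants never depend on $B$, on $\lambda$, or on the functions involved.

Unless stated otherwise, balls meet $\Omega$ and have radius at most a small $r_0=r_0(\Omega)$. For such a ball there is a domain $D_B$ with $B\cap\Omega\subset D_B\subset B^*\cap\Omega$ that is star-shaped with respect to a ball of radius comparable to $r$. One takes $B$ itself or a coordinate cylinder. On $D_B$ the Sobolev and Poincaré inequalities hold with scale-invariant constants. So does Bogovskiĭ's theorem: each $g\in L^2(D_B)$ of mean zero equals $\operatorname{div}b$ for some $b\in H^1_0(D_B)$ with $\|\nabla b\|\lesssim\|g\|$.

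We use Shen's real-variable lemma [S18, §4.2], which develops an argument of Caffarelli and Peral. The version with an arbitrary dilation factor follows from his by covering.

**Lemma 4.** *Given $2<q<q_1$ and $\Lambda,N\ge1$, there are $\eta,C>0$, depending only on these numbers and $n$, with the following property. Let $0\le F\in L^2(4B_0)$ and $0\le G\in L^q(4B_0)$. Suppose that on each ball $B$ with $\Lambda B\subset4B_0$ we have $F\le F_1+F_2$, where*
$$\langle F_1\rangle_{q_1,B}\le N\big(\langle F\rangle_{2,\Lambda B}+\langle G\rangle_{2,\Lambda B}\big),\qquad \langle F_2\rangle_{2,B}\le\eta\langle F\rangle_{2,\Lambda B}+N\langle G\rangle_{2,\Lambda B}.$$
*Then $\langle F\rangle_{q,B_0}\le C(\langle F\rangle_{2,4B_0}+\langle G\rangle_{q,4B_0})$.*

It has a standard consequence. Let $T_j$ be uniformly bounded linear operators on $L^2(\Omega)$ such that $\langle T_jf\rangle_{q_1,B}\lesssim\langle T_jf\rangle_{2,B^*}$ whenever $f=0$ in $B^*$. Then
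$$\Big\|\big(\textstyle\sum_j|T_jf_j|^2\big)^{1/2}\Big\|_q\lesssim\Big\|\big(\sum_j|f_j|^2\big)^{1/2}\Big\|_q\qquad(2\le q<q_1).\tag{4}$$
Indeed, let $F$ and $G$ be the two square functions. Define $F_1$ and $F_2$ like $F$, using $f_j1_{\Omega\setminus B^*}$ and $f_j1_{B^*}$. The $L^2$ bound and Minkowski's inequality give the hypotheses of Lemma 4. Then cover $\Omega$ by finitely many balls $B_0$.

Define
$$W=\{h\in H^1(\Omega):h=0\text{ a.e. on }\Gamma_o\}.$$
Put $c_B(h)=0$ if $B$ meets $\Gamma_o$. Otherwise let $c_B(h)$ be the mean of $h$ over $B\cap\Omega$. Note that $\zeta(h-c_B(h))\in W$ for $h\in W$ and $\zeta\in C_c^\infty(B)$.

**Lemma 5.**

(a) *Let $g\in L^2$ vanish outside $B$. Assume that $\int g=0$ or that $B$ meets $\Gamma_o$. Then $g=\operatorname{div}b$ for some $b\in V$, supported in $B^*$, with $\|b\|_{(r)}\lesssim r\|g\|$. The assumption holds if $g=\operatorname{div}w$ with $w\in V$ supported in $B$.*

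(b) *Every bounded antilinear functional on $V$ that vanishes on $V_\sigma$ has the form $(\pi,\operatorname{div}v)$ with $\pi\in L^2$. If $|(\pi,\operatorname{div}v)|\le M\|v\|_{(r)}$ for all $v\in V$ supported in $B^*$, then $\|\pi-c_B(\pi)\|_B\lesssim rM$.*

(c) $H^\perp=\nabla W$.

(d) *For $h\in W$ and $1\le s\le t<\infty$ with $\frac1s-\frac1t\le\frac1{2n}$, we have $\langle h-c_B(h)\rangle_{t,B}\lesssim r\langle\nabla h\rangle_{s,B^*}$.*

*Proof.* (a) If $\int g=0$, use Bogovskiĭ's theorem. Otherwise take $v$ from (O) at a point of $B\cap\Gamma_o$, and apply that theorem in $D_{2B}$ to $g-(r^{1-n}\int g)\operatorname{div}v$. The last assertion follows from the divergence theorem.

(b) The range of $\operatorname{div}:V\to L^2$ contains all functions of mean zero, so it is closed. This gives $\pi$. Apply (a) to $g=(\pi-c_B(\pi))1_B$. Then $\|g\|^2=(\pi,\operatorname{div}b)\lesssim rM\|g\|$.

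(c) Integration by parts gives $\nabla W\perp V_\sigma$. Conversely, let $g\perp V_\sigma$. By (b), $(g,v)=-(h,\operatorname{div}v)$ on $V$ for some $h\in L^2$. Hence $g=\nabla h$ and $\int_\Gamma h\,\bar v\cdot\nu=0$ for all $v\in V$. Multiplying $v$ by Lipschitz functions, we find $h\,\bar v\cdot\nu=0$ a.e.

The field in (O) satisfies $\int_\Gamma|v|^2\lesssim\|v\|^2+\|v\|\|\nabla v\|\lesssim r^{n-1}$. By Cauchy–Schwarz, $v\cdot\nu\ne0$ on a subset of $\Gamma_o\cap B(x,r)$ of surface measure $\gtrsim r^{n-1}$. So no point of $\Gamma_o$ is a density point of $\{h\ne0\}\subset\Gamma$, and $h\in W$.

(d) Let $m$ be the mean of $h$ on $D_{4B}$. The Sobolev–Poincaré inequality gives the estimate for $h-m$. This suffices if $B$ misses $\Gamma_o$. Otherwise, the measure bound just proved and the $W^{1,1}$ trace inequality give
$$|m|\,r^{n-1}\lesssim\int_{\Gamma\cap2B}|h-m|\lesssim\int_{B^*}|\nabla h|.\qquad\square$$

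## 4. Potential flows

Call $z$ a *potential flow in $B$* if $z=\nabla h$ in $B\cap\Omega$ for some $h\in W$, and $(z,\nabla\psi)=0$ for all $\psi\in W$ supported in $B$.

By Lemma 5(c), $Pf$ is a potential flow in any ball on which $f$ vanishes. Suppose that
$$\langle z\rangle_{q_1,B}\lesssim\langle z\rangle_{2,B^*}\quad\text{for all potential flows in }B^*.\tag{5}$$
Then (4) shows that $P$ is bounded on $L^t$ for $2\le t<q_1$. The following converse is modelled on Shen's criterion for Riesz transforms [S05].

**Lemma 6.** *If $q\ge2$ and $P$ is bounded on $L^q$, then (5) holds for some $q_1>q$. In particular, (5) always holds for some $q_1>2$.*

*Proof.* Let $2\le t\le q$ and $\frac1s=\frac1t+\frac1{2n}$. By interpolation and duality, $P$ is bounded on $L^{t'}$. For $g\in C_c^\infty(\Omega;\mathbb C^n)$ write $(I-P)g=\nabla\psi$ with $\psi\in W$. Then $\|\nabla\psi\|_{t'}\lesssim\|g\|_{t'}$.

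Let $\zeta\in C_c^\infty(2B)$ be a standard cutoff equal to $1$ on $B$. Put $\tilde h=h-c_{2B}(h)$ and $\tilde\psi=\psi-c_{2B}(\psi)$. Since $\zeta\tilde h$ and $\zeta\tilde\psi$ belong to $W$,
$$(\nabla(\zeta\tilde h),g)=(\nabla(\zeta\tilde h),\nabla\psi)=(\tilde h\nabla\zeta,\nabla\psi)-(\nabla h,\tilde\psi\nabla\zeta).$$
Apply Lemma 5(d) to $h$ with exponents $(s,t)$, and to $\psi$ with exponents $(t',s')$. The right side is then $\lesssim r^{n/t}\langle z\rangle_{s,B^*}\|g\|_{t'}$. Hence
$$\langle z\rangle_{t,B}\lesssim\langle z\rangle_{s,B^*}.$$
For $t=q$, Gehring's lemma raises the exponent on the left to some $q_1>q$. Finitely many further applications of the inequality lower the exponent on the right to $2$. $\square$

Next we show that $P$ preserves smallness in a weak norm.

**Lemma 7.** *There is $\theta\in(0,1/4]$ with the following property. Let $\rho\le r_0$ and $0<\epsilon\le1$. Suppose that $\|e\|\le M$ and that $|(e,\varphi)|\le\epsilon M\|\varphi\|_{(\rho)}$ for all $\varphi\in H^1_0$. Then*
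$$|(Pe,g)|\lesssim\epsilon^\theta M\|g\|_{(\rho)}\qquad\text{for all }g\in H^1(\Omega;\mathbb C^n).$$

*Proof.* Fix $t>2$ so close to $2$ that $H^1\subset L^t$, that $P$ is bounded on $L^t$, and that (5) holds with exponent $t$. For $B$ of radius $\rho$, split $g$ into its parts inside and outside $B^*$. Estimate the first part by the $L^t$ bound and Sobolev's inequality, and the second by (5). After enlarging $B^*$ we get
$$\langle Pg\rangle_{t,B}\lesssim\big\langle|g|+\rho|\nabla g|+|Pg|\big\rangle_{2,B^*}.$$

Let $d=\operatorname{dist}(\cdot,\Gamma)$ and $\delta\le\rho$. The set $B\cap\{d<2\delta\}$ has measure $\lesssim(\delta/\rho)|B|$. Hölder's inequality and summation over a cover of bounded overlap give
$$\|Pg\|_{L^2(\{d<2\delta\})}\lesssim(\delta/\rho)^{1/2-1/t}\|g\|_{(\rho)}.$$

Also $Pg=g-\nabla h$, where $\Delta h=\operatorname{div}g$ and $\|\nabla h\|\le\|g\|$. Interior $H^2$ estimates give
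$$\|\nabla Pg\|_{L^2(\{d>\delta\})}\lesssim\|\nabla g\|+\delta^{-1}\|g\|.$$

Choose a cutoff $\chi$ with $\chi=0$ for $d\le\delta$, $\chi=1$ for $d\ge2\delta$, and $|\nabla\chi|\le1/\delta$. Then $\chi Pg\in H^1_0$. Splitting $Pg=\chi Pg+(1-\chi)Pg$ yields
$$|(e,Pg)|\lesssim\big(\epsilon\rho/\delta+(\delta/\rho)^{1/2-1/t}\big)M\|g\|_{(\rho)}.$$
Take $\delta=\rho\sqrt\epsilon$. $\square$

## 5. Resolvent solutions are close to potential flows

Fix $\omega\in(\pi/2,\pi)$. For $\lambda\in c_0+\overline{\Sigma_\omega}$ and $f\in L^2$ put
$$\ell=|\lambda|^{-1/2}\lesssim1,\qquad J_\lambda=\lambda(\lambda+A)^{-1}P,\qquad u=J_\lambda f.$$
The spectral theorem and (2) give
$$\|u\|_{(\ell)}\lesssim\|f\|.\tag{6}$$
By Lemma 5(b) there is a rescaled pressure $\pi\in L^2$ with
$$(u-f,v)+\lambda^{-1}a(u,v)=-(\pi,\operatorname{div}v)\qquad(v\in V).\tag{7}$$

We first prove a Caccioppoli inequality by the method of Giaquinta and Modica.

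**Lemma 8.** *If $f=0$ in $2B$, then $\|\nabla u\|_B\lesssim(r^{-1}+\ell^{-1})\|u\|_{2B}$.*

*Proof.* Put $\beta(r)=r^{-1}+\ell^{-1}$, and assume first that $f=0$ in $B^*$. Let $\zeta\in C_c^\infty(2B)$ be a standard cutoff equal to $1$ on $B$. Lemma 5(a) gives $b$ with $\operatorname{div}b=\operatorname{div}(\zeta^2u)=2\zeta\nabla\zeta\cdot u$ and $\|b\|_{(r)}\lesssim\|u\|_{2B}$.

Testing (7) with $\zeta^2u-b\in V_\sigma$ gives
$$a(u,\zeta^2u)=a(u,b)-\lambda(u,\zeta^2u-b).$$
Moreover
$$|a(\zeta u,\zeta u)-a(u,\zeta^2u)|\lesssim\int_{2B}\big(r^{-1}|u||\nabla u|+r^{-2}|u|^2\big).$$
By (2) and Young's inequality, for every $\epsilon>0$,
$$\|\nabla u\|_B^2\le\epsilon\|\nabla u\|_{\Lambda B}^2+C_\epsilon\beta(r)^2\|u\|^2_{\Lambda B}.\tag{8}$$

Now assume only that $f=0$ in $2B$. Let $Z<\infty$ be the supremum of $\beta(\rho)^{-2}\|\nabla u\|^2_{B(y,\rho)}$ over all $B(y,2\rho)\subset2B$. Cover $B(y,\rho)$ by boundedly many balls of radius $\rho/(2\Lambda)$ centred in it, and apply (8) to each. Their $\Lambda$-fold dilates compete in the supremum. Hence $Z\le C\epsilon Z+C_\epsilon\|u\|_{2B}^2$. Choose $\epsilon$ small. $\square$

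Averaging the pressure at scale $\ell$ shows that $u-f$ is weakly close to a gradient.

**Lemma 9.** *Let $\ell\le r_0$ and $U=|f|+|u|+\ell|\nabla u|$. There is $h\in W$ such that, for every ball $B$ of radius at least $\ell$ (however large),*
$$\|\nabla h\|_B\lesssim\|U\|_{B^*},\qquad |(u-f-\nabla h,\varphi)|\lesssim\ell\,\|U\|_{B^*}\|\nabla\varphi\|$$
*for all $\varphi\in H^1_0$ supported in $B$.*

*Proof.* Take a partition of unity $\chi_i\in C_c^\infty(B_i)$ on $\overline\Omega$, where the balls $B_i$ have radius $\ell$ and bounded overlap, and $|\nabla\chi_i|\lesssim1/\ell$. Put $c_i=c_{B_i}(\pi)$ and $h=\sum_ic_i\chi_i$. Then $h\in W$, because $c_i=0$ whenever $B_i$ meets $\Gamma_o$.

By (2), (7) and Lemma 5(b), $\|\pi-c_i\|_{B_i}\lesssim\ell\|U\|_{B_i^*}$. In $\Omega$ we have
$$\pi-h=\sum_i\chi_i(\pi-c_i),\qquad\nabla h=\sum_i(c_i-\pi)\nabla\chi_i.$$
Therefore $\ell^{-1}\|\pi-h\|_B+\|\nabla h\|_B\lesssim\|U\|_{B^*}$. Finally, (7) gives
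$$(u-f-\nabla h,\varphi)=-(\pi-h,\operatorname{div}\varphi)-\lambda^{-1}a(u,\varphi),$$
and the second estimate follows from (2) and Poincaré's inequality. $\square$

We now turn weak closeness into strong closeness. The argument is a quantitative form of the div–curl principle.

**Proposition 10.** *Let $r\ge\ell$ and $f=0$ in $B^*$. Then $u=z+v$, where $z$ is a potential flow in $B$ and*
$$\|v\|_B\lesssim(\ell/r)^{\theta/2}\|u\|_{B^*}.$$

*Proof.* Let $B_1$ be a dilate of $B$ containing the enlarged balls that Lemma 5 associates with $2B$. Let $\chi\in C_c^\infty(2B_1)$ be a standard cutoff equal to $1$ on $B_1$. Put $M=\|u\|_{B^*}$, with $B^*$ so large that Lemma 8 gives $\|U\|_{(2B_1)^*}\lesssim M$.

*The decomposition.* Take $h$ from Lemma 9 and set
$$e=\chi(u-\nabla h),\qquad v=Pe,\qquad z=u-v.$$
By Lemma 9, $\|e\|\lesssim M$ and $|(e,\varphi)|\lesssim(\ell/r)M\|\varphi\|_{(r)}$ for all $\varphi\in H^1_0$. Thus $\|v\|\lesssim M$, and Lemma 7 gives
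$$|(v,g)|\lesssim(\ell/r)^\theta M\|g\|_{(r)}\qquad(g\in H^1).\tag{9}$$
Write $v=e-\nabla k$ with $k\in W$, and put $\Phi=h+k\in W$. Then $z=\nabla\Phi$ in $B_1\cap\Omega$, and $z\in H$. So $z$ is a potential flow in $B_1$, with $\|z\|_{B_1}\lesssim M$.

*The estimate.* Let $0\le\zeta\in C_c^\infty(2B)$ be a standard cutoff equal to $1$ on $B$. Put $\tilde\Phi=\Phi-c_{2B}(\Phi)$. Since $v\perp\nabla(\zeta\tilde\Phi)$,
$$(v,\zeta z)=-(v,\tilde\Phi\nabla\zeta).$$
By Lemma 5(d), $\|\tilde\Phi\nabla\zeta\|_{(r)}\lesssim M$.

Lemma 5(a) gives $b\in V$ with $\operatorname{div}b=\nabla\zeta\cdot u$ and $\|b\|_{(r)}\lesssim M$. The field $\varphi=\zeta u-b$ lies in $V_\sigma$ and is supported in $B_1$. Hence $(z,\varphi)=(\nabla\Phi,\varphi)=0$, and (7) yields
$$(v,\varphi)=(u,\varphi)=-\lambda^{-1}a(u,\varphi).$$
Since $\zeta v=\varphi+b-\zeta z$, we obtain
$$\int\zeta|v|^2+\lambda^{-1}a(u,\varphi)=(v,\,b+\tilde\Phi\nabla\zeta).\tag{10}$$
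By (9), the right side is $O((\ell/r)^\theta M^2)$.

Let $E=\int\zeta\,\mathbb A\nabla u:\overline{\nabla u}\ge0$. The difference $a(u,\varphi)-E$ consists of a term containing $\nabla\zeta$, the boundary term $\int_\Gamma\zeta\kappa u\cdot\bar u$, and $-a(u,b)$. Since $\|\nabla u\|_{B_1}\lesssim M/\ell$, each of these is $O(M^2/(\ell r))$, by (2) and the trace inequality. Thus (10) gives
$$\Big|\int\zeta|v|^2+\lambda^{-1}E\Big|\lesssim(\ell/r)^\theta M^2.$$
Because $|\arg\lambda|\le\omega<\pi$, the left side is at least $\sin\omega\int\zeta|v|^2$. $\square$

## 6. The reverse Hölder inequality

Our aim is to prove, uniformly in $\lambda$,
$$\langle u\rangle_{q,B}\lesssim\langle u\rangle_{2,B^*}\qquad\text{if }u=J_\lambda f\text{ and }f=0\text{ in }B^*.\tag{11}$$
We treat small and large scales separately, as is done in homogenization (Avellaneda and Lin; see [S18]).

**Lemma 11 (small scales).** *Let $2<q<\infty$ and assume (L), (D) or (R). Then there is $\delta>0$ such that (11) holds for $r\le\delta\ell$.*

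*Proof.* **(L).** For $r\le\ell$, Sobolev's inequality on $D_B$ bounds $\langle u\rangle_{q,B}$ by a multiple of $\langle|u|+r|\nabla u|\rangle_{2,B^*}$. Apply Lemma 8.

**(D).** We use a known estimate for the steady no-slip problem on Lipschitz domains (Brown–Shen, Mitrea–Wright; see [S26, Lemma 2.2]). For some $s>\frac{2n}{n-1}$, local solutions of $-\Delta u+\nabla\pi=F$, $\operatorname{div}u=0$, that vanish on $\Gamma\cap B^*$ satisfy
$$r\langle\nabla u\rangle_{s,B}\lesssim\langle u\rangle_{s,B^*}+r^2\langle F\rangle_{s,B^*}.$$
We may take $s$ to satisfy (L). For $F=-\lambda u$ and $r\le\delta\ell$, the first case bounds the right side by an $L^2$ average of $u$. Sobolev's inequality gives (11) whenever $\frac1q\ge\frac1s-\frac1n$. This covers (D), with $\varepsilon=\frac{n-1}{2n}-\frac1s$.

**(R).** We claim that there are $\Lambda,N$ such that, for every $\eta>0$, there is $\delta>0$ with
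$$\big\langle(|u|-N\langle u\rangle_{2,\Lambda B})_+\big\rangle_{2,B}\le\eta\langle u\rangle_{2,\Lambda B}\quad\text{if }r\le\delta\ell\text{ and }f=0\text{ in }\Lambda B.\tag{12}$$
Given (12), apply Lemma 4 with $F=|u|$, $G=0$ and $F_1=\min(|u|,N\langle u\rangle_{2,\Lambda B})$. This proves the lemma.

Let $\mathbf B$ be the unit ball, and fix $\Lambda$ large. Consider first the model problem: the steady Stokes system in $3\mathbf B\cap\Omega_\infty$ with a constant tensor $\mathbb A(x_\infty)$ and $\kappa=0$. Here $\Omega_\infty$ is $\mathbb R^n$, or a half-space carrying one of the four conditions in the definition of a regular problem.

The proof of Lemma 8 applies to the model problem, with constants depending only on $n$, $\mu_0$ and $\|\mathbb A\|_\infty$. Tangential difference quotients of a solution are again solutions. Hence each tangential derivative, of any order, is bounded in $H^1(2\mathbf B\cap\Omega_\infty)$ by the $L^2$ norm of the solution. Sobolev's embedding, applied in the tangential variables and then in the normal variable, bounds the solution on $\mathbf B\cap\Omega_\infty$. Let $N$ be such a bound for all model solutions of $L^2$ norm at most $|\Lambda\mathbf B|^{1/2}$.

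Suppose that (12) fails for some $\eta$. Then there are counterexamples on balls $B(x_k,r_k)$ with $r_k/\ell_k\to0$ and $x_k\to x_\infty$. Rescale these balls to $\mathbf B$, and normalize the rescaled solutions by $\langle u_k\rangle_{2,\Lambda\mathbf B}=1$. Since $\Gamma\in C^1$, a subsequence of the rescaled domains $\Omega_k$ converges locally in $C^1$ to some $\Omega_\infty$. This is $\mathbb R^n$ or a half-space with normal $\nu(x_\infty)$.

By Lemma 8 and reflection across the boundary graph, the $u_k$ have extensions bounded in $H^1(3\mathbf B)$. A subsequence converges to some $u_\infty$, weakly in $H^1$ and strongly in $L^2$. The traces on $\partial\Omega_k$, written in graph coordinates, converge locally in $L^2$. Therefore $u_\infty$ is divergence free in $3\mathbf B\cap\Omega_\infty$, and $\Pi(x_\infty)u_\infty=u_\infty$ on the flat boundary.

For test fields in the rescaled space $V$ that are supported in $3\mathbf B$, equation (7) becomes
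$$\int_{\Omega_k}\mathbb A_k\nabla u_k:\overline{\nabla\varphi}+r_k\int_{\partial\Omega_k}\kappa_ku_k\cdot\bar\varphi+\lambda_kr_k^2\int_{\Omega_k}u_k\cdot\bar\varphi=\int_{\Omega_k}\pi_k\operatorname{div}\bar\varphi .$$
Subtracting $c_{3\mathbf B}(\pi_k)$ from $\pi_k$ does not change this identity. After this subtraction, Lemmas 5(b) and 8 bound $\pi_k$ in $L^2(3\mathbf B)$. So we may assume that $\pi_k$ converges weakly.

Let $\Pi_k$ be the rescaled Whitney extension of $\Pi$. On $3\mathbf B\cap\Omega_k$ we have $\Pi_k\to\Pi(x_\infty)$ uniformly, and $\nabla\Pi_k\to0$ in $L^2$ by (3). Test with $\varphi_0+\Pi_k\psi$, where $\varphi_0\in C_c^\infty(3\mathbf B\cap\Omega_\infty)$ and $\psi\in C_c^\infty(3\mathbf B)$. If $\Omega_\infty=\mathbb R^n$, take $\psi=0$. The second and third integrals tend to zero. The limits $\varphi_0+\Pi(x_\infty)\psi$ are dense among the test fields of the model problem.

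Thus $u_\infty$ solves the model problem, and $|u_\infty|\le N$ on $\mathbf B\cap\Omega_\infty$. Strong convergence gives $(|u_k|-N)_+\to0$ in $L^2(\mathbf B\cap\Omega_k)$, a contradiction. $\square$

**Proposition 12 (all scales).** *Suppose that (5) holds with exponent $q_1$. Let $2<q<q_1$ and assume (L), (D) or (R). Then (11) holds for all $r\le r_0$.*

*Proof.* Let $\tau=K\ell$, with $K\ge1$ to be chosen. By Lemma 11 and covering,
$$\langle u\rangle_{q,B}\le C_K\langle u\rangle_{2,2B}\qquad\text{if }r\le\tau\text{ and }f=0\text{ in }2B.\tag{13}$$
It remains to consider a ball $B_0$ of radius at least $\tau$, with $f=0$ in $5B_0$. Put
$$F(x)=\langle u\rangle_{2,B(x,\tau)}.$$
We verify the hypotheses of Lemma 4 with $G=0$, and with $\Lambda$ and $N$ *independent of $K$*.

*Balls $B$ with $r\le\tau$.* Let $x\in B$ and $y\in B(x,\tau)$. Then $B(y,\tau)\cap2B$ contains a ball of radius $r/2$. Fubini's theorem therefore gives $\sup_BF\le C_n\langle F\rangle_{2,2B}$. Take $F_1=F$ and $F_2=0$.

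*Balls $B$ with $r>\tau$.* Apply Proposition 10 on a dilate of $B$ so large that (5) applies to $z$ on $2B$. Put $F_1(x)=\langle z\rangle_{2,B(x,\tau)}$ and $F_2(x)=\langle v\rangle_{2,B(x,\tau)}$. By Jensen's inequality and Fubini's theorem,
$$\langle F_1\rangle_{q_1,B}\lesssim\langle z\rangle_{q_1,2B}\lesssim\langle u\rangle_{2,B^*},\qquad\langle F_2\rangle_{2,B}\lesssim\langle v\rangle_{2,2B}\lesssim K^{-\theta/2}\langle u\rangle_{2,B^*}.$$
Also $\langle u\rangle_{2,B^*}\lesssim\langle F\rangle_{2,2B^*}$.

Fix $K$ so large that Lemma 4 applies. It gives
$$\langle F\rangle_{q,B_0}\lesssim\langle F\rangle_{2,4B_0}\lesssim\langle u\rangle_{2,5B_0}.$$
Finally, by (13),
$$\int_{\frac12B_0}|u|^q\le\int_{B_0}\langle u\rangle_{q,B(x,\tau/2)}^q\,dx\le C_K^q\int_{B_0}F^q.\qquad\square$$

## 7. Proofs of Theorem 1 and Corollary 2

**Each of 2, 3 and 4 implies 1.** For statement 4, take $m=1$. For statement 2, use $J_\lambda f\to Pf$ in $L^2$ as $\lambda\to+\infty$, and Fatou's lemma. (For no slip this implication is in [S26].)

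For statement 3, take $f=1_{(0,\tau)}g$ with $g\in L^2\cap L^q$. Then $u'=e^{-tA}Pg$ on $(0,\tau)$. So $\|e^{-tA}Pg\|_q\le C\|g\|_q$ for some $t<\tau$. Let $\tau\to0$ and use Fatou's lemma.

**1 implies 2 and 3.** Let $\bar q=\max(q,q')$. By duality $P$ is bounded on $L^{\bar q}$, so Lemma 6 gives (5) with some $q_1>\bar q$. Conditions (L), (D) and (R) are open in $q$ and invariant under $q\mapsto q'$. Proposition 12 therefore gives (11) with an exponent larger than $\bar q$.

By (4) and the identity $J_\lambda^*=J_{\bar\lambda}$, there is $t_0>\bar q$ such that
$$\{J_\lambda:\lambda\in c_0+\overline{\Sigma_\omega}\}\text{ is }\mathcal R\text{-bounded on }L^t\text{ for }t_0'\le t\le t_0.\tag{14}$$
Here we use that $\mathcal R$-boundedness on $L^t$ is equivalent to the square function estimate in (4). In particular, statement 2 holds.

For $q\ge2$, let $A_q$ be the part of $A$ in $X_q=H\cap L^q$. It is densely defined, because of the resolvent bound and the reflexivity of $X_q$. For $q<2$, let $A_q=(A_{q'})^*$. In both cases $(\lambda+A_q)^{-1}=\lambda^{-1}J_\lambda|_{X_q}$.

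By (14), $c_0+A_q$ is $\mathcal R$-sectorial of angle $0$. Weis's theorem [W] states that, on a UMD space, $\mathcal R$-sectoriality of angle less than $\pi/2$ implies maximal $L^p$-regularity for $1<p<\infty$. The shift $c_0$ is irrelevant on finite intervals. This proves statement 3.

**1 implies 4.** We use the almost-orthogonality idea of Kalton, Kunstmann and Weis; see [KW]. Let $L=c_0+A\ge1$ and $\|m\|_\infty\le1$. Put $\phi_j(z)=(1+4^{-j}z)^{-1}$ for $j\ge0$, and $\phi_{-1}=0$. Define
$$m_j=m\,(\phi_j-\phi_{j-1}),\qquad S_j=m_j(L)P.$$
Then $\sum_{j\ge0}S_j=m(L)P$ strongly in $L^2$.

The integrals of $|m_j(z)|/(1+|z|)$ over $\partial\Sigma_{\vartheta/2}$ are bounded uniformly in $j$. By Cauchy's formula, the $S_j$ lie in a fixed multiple of the closed absolutely convex hull of the family (14). So $\{S_j\}$ is $\mathcal R$-bounded on $L^{t_0}$ and on $L^{t_0'}$.

Regard $S_j$ as an operator on $\mathbb R^n$, by restriction and extension by zero. Let $\Delta_k$, $k\ge0$, be smooth self-adjoint inhomogeneous Littlewood–Paley operators with $\sum_k\Delta_k^2=I$. Put $\Delta_k=0$ for $k<0$. We claim that
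$$\|\Delta_kS_j\|_{2\to2}+\|S_j\Delta_k\|_{2\to2}\lesssim2^{-\theta|j-k|}.\tag{15}$$
Since $S_j^*$ has the same form as $S_j$, it suffices to treat $\Delta_kS_j$. We may assume that $|j-k|$ is large.

Let $k>j$. We have $\|S_jf\|_{(2^{-j})}\lesssim\|f\|$. Extension by zero is bounded on $H^{1/4}$, so $\|S_jf\|_{H^{1/4}(\mathbb R^n)}\lesssim2^{j/4}\|f\|$. This gives (15).

Let $k<j$. Put $g=m(L)Pf\in H$ and $\lambda_j=c_0+4^j$. Then, in $L^2$,
$$S_jf=(J_{\lambda_j}g-g)-(J_{\lambda_{j-1}}g-g)+O(4^{-j}\|f\|).$$
Apply (6), and Lemma 9 with a ball containing $\overline\Omega$. We get $J_{\lambda_j}g-g=Pe$, where $e=J_{\lambda_j}g-g-\nabla h$ satisfies
$$\|e\|\lesssim\|f\|,\qquad|(e,\varphi)|\lesssim2^{-j}\|f\|\|\nabla\varphi\|\quad(\varphi\in H^1_0).$$
Lemma 7 with $\rho=r_02^{-k}$ gives $|(Pe,\Delta_kG)|\lesssim2^{-\theta(j-k)}\|f\|\|G\|_{L^2(\mathbb R^n)}$. The term with $j-1$ is handled in the same way. This proves (15).

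For $i,k\in\mathbb Z$ consider the diagonal operator $(f_j)\mapsto(\Delta_{j+i}S_j\Delta_{j+k}f_j)$. By (15), its norm on $L^2(\ell^2)$ is $\lesssim2^{-\theta\max(|i|,|k|)}$. It is uniformly bounded on $L^{t_0}(\ell^2)$ and $L^{t_0'}(\ell^2)$. By interpolation, its norm on $L^q(\ell^2)$ is $\lesssim2^{-\theta'\max(|i|,|k|)}$ for some $\theta'>0$. The Littlewood–Paley inequality now gives
$$|(m(L)Pf,G)|\le\sum_{i,k}\Big|\sum_j\big(\Delta_{j+i}S_j\Delta_{j+k}\,\Delta_{j+k}f,\ \Delta_{j+i}G\big)_{L^2(\mathbb R^n)}\Big|\lesssim\|f\|_q\|G\|_{q'}.$$
Theorem 1 is proved. $\square$

**Proof of Corollary 2.** By Lemma 6 and duality, $P$ is always bounded on $L^q$ for $q$ near $2$.

By Lemma 5(c), $P$ is the Helmholtz projection if $\Gamma_o=\emptyset$, and $P=I-\nabla\Delta_D^{-1}\operatorname{div}$ if $\Gamma_o=\Gamma$. The following facts about these two operators are known [JK, FMM, M, SS].

- On Lipschitz domains they are bounded for $3/2-\varepsilon<q<3+\varepsilon$ if $n\ge3$, and for $4/3-\varepsilon<q<4+\varepsilon$ if $n=2$.
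- For each $q$ outside $[3/2,3]$, respectively $[4/3,4]$, each is unbounded on some Lipschitz domain.
- On $C^1$ domains they are bounded for $1<q<\infty$.

Now let $\Gamma_o$ be a union of components. A small ball meets at most one component. So, after a cutoff, a potential flow in that ball is a potential flow for one of these two pure problems. Lemma 6 for the pure problems gives (5). Hence $P$ is bounded in the same ranges.

It remains to intersect these ranges with (L), (D) or (R). Note that $\frac1n>\frac16$ for $n\le5$, and $\frac3{2n}\ge\frac16$ for $n\le9$. Optimality follows because statement 1 is necessary for each of the others. $\square$

## 8. Proof of Theorem 3

We adapt the Fujita–Kato iteration. Since $L^3$ bounds for the gradient are not available, we use local $L^2$ averages instead.

Let $T$ be small and $0<t\le T$. Summing over a grid of cubes $Q$ of side $\sqrt t$, define
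$$[g]_s=\Big(\sum_Q|Q|\,\langle g\rangle_{s,Q}^3\Big)^{1/3}.$$
Hölder's inequality, the inclusions $\ell^2\subset\ell^3\subset\ell^6$, and the local Sobolev inequality give
$$\begin{gathered}[g]_2\le\|g\|_3,\qquad[g]_2\le t^{-1/4}\|g\|,\qquad\|g\|_6\le t^{-1/4}[g]_6,\\ \|gh\|_{3/2}\le[g]_6[h]_2,\qquad[g]_6\lesssim[g]_2+\sqrt t\,[\nabla g]_2.\end{gathered}\tag{16}$$

**The linear part.** Let $y(t)=e^{-tA}u_0$. The exponent $3$ satisfies (L), so the semigroup is analytic on $X_3$. Thus $\|y\|_3+t\|Ay\|_3\lesssim\|u_0\|_3$.

We have $y=J_{1/t}g$ with $g=y+tAy$. For $B$ of radius $\sqrt t$, split $g$ into its parts inside and outside $2B$. Then (6) and Lemma 8 give $\sqrt t\|\nabla y\|_B\lesssim\|y\|_{2B}+\|g\|_{2B}$. By (16),
$$[y]_6+\sqrt t\,[\nabla y]_2+t^{1/4}\|y\|_6\lesssim\|u_0\|_3.\tag{17}$$
Moreover,
$$\epsilon(T):=\sup_{t\le T}\big(\sqrt t\,[\nabla y]_2+t^{1/4}\|y\|_6\big)\to0\qquad(T\to0).$$
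Indeed, if $u_0\in D(A_3)$, then $y$ is bounded in $H^1$ and $\epsilon(T)=O(T^{1/4})$. The general case follows by density and (17).

**The Duhamel operator.** Sobolev's inequality gives $\|w\|_3\lesssim t^{-1/4}\|w\|_{(\sqrt t)}$. Hence $\|e^{-tA}P\|_{2\to3}\lesssim t^{-1/4}$. By duality and the semigroup law,
$$\|e^{-tA}Pg\|_{(\sqrt t)}\lesssim t^{-1/4}\|g\|_{3/2}.\tag{18}$$
Put $\mathcal Dg(t)=\int_0^te^{-(t-s)A}Pg(s)\,ds$. Integrating (18), and using $p>4$, we obtain
$$\|\mathcal Dg\|_{Y_T}\lesssim\sup_{t\le T}\sqrt t\,\|g(t)\|_{3/2},\qquad\|\mathcal Df\|_{Y_T}\lesssim T^{1/2-1/p}\|f\|_{L^p(L^{3/2})}.$$
In both cases the integral is continuous on $(0,T]$ with values in $V_\sigma$, since the singularities are integrable.

**The nonlinearity.** For $w\in Y_T$, (16) gives $[w]_6+t^{1/4}\|w\|_6+t^{1/4}\|\nabla w\|\lesssim\|w\|_{Y_T}$. We use
$$\|(y+w)\cdot\nabla y\|_{3/2}\le[y+w]_6[\nabla y]_2,\qquad\|(y+w)\cdot\nabla w\|_{3/2}\le\|y+w\|_6\|\nabla w\|.$$
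So $\Psi(w)=\mathcal D\big(f-(y+w)\cdot\nabla(y+w)\big)$ satisfies
$$\|\Psi(0)\|_{Y_T}\lesssim T^{1/2-1/p}\|f\|_{L^p(L^{3/2})}+\epsilon(T)\|u_0\|_3,$$
$$\|\Psi(w_1)-\Psi(w_2)\|_{Y_T}\lesssim\big(\epsilon(T)+\|w_1\|_{Y_T}+\|w_2\|_{Y_T}\big)\|w_1-w_2\|_{Y_T}.\tag{19}$$
Applying these bounds on shrinking intervals shows that $\Psi$ maps $Y_T$ into itself. For small $T$ it is a contraction on a small ball. Its fixed point $w$ gives the solution $u=y+w$. By (17), the contraction is uniform for nearby data and depends continuously on them. Since $\|w(t)\|_3\to0$ as $t\to0$, we have $u\in C([0,T];L^3)$.

**Uniqueness and regularity.** By (19), two fixed points agree on some interval $(0,t_1]$. Both solutions are bounded in $H^1$ on $[t_1,T]$. By (18), their difference $d$ satisfies
$$\|d(t)\|_{H^1}\le C\int_{t_1}^t(t-s)^{-3/4}\|d(s)\|_{H^1}\,ds,$$
so it vanishes.

Finally, $f-u\cdot\nabla u\in L^p(\delta/2,T;L^{3/2})$. Restart the equation at time $\delta/2$, and use analyticity and Theorem 1 with $q=3/2$. This gives the stated regularity. $\square$

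## 9. Condition (B2d) must be excluded

The arXiv version of [BKP] includes (B2d) in its maximal regularity theorem. That case is false on every bounded smooth domain.

Let $h$ be a harmonic polynomial, and set
$$f=\nabla h,\qquad u=t\nabla h,\qquad\pi=0.$$
Then $\partial_tu-\mu\Delta u+\nabla\pi=f$, $\operatorname{div}u=0$ and $u(0)=0$. Since $Ru=0$ and $\pi=0$ everywhere, (B2d) holds.

The asserted estimate would give $\|\nabla h\|_{W^{2,p}}\le C\|\nabla h\|_{L^p}$ for all harmonic polynomials $h$. Their gradients form an infinite-dimensional space, so this contradicts Rellich's theorem.

On bounded $C^{2,1}$ domains with constant viscosity, each of the other six energy preserving conditions defines a regular problem. Corollary 2 covers them for all $1<q<\infty$.

## References

- [BKP] D. Bothe, M. Köhne, J. Prüss, *On a class of energy preserving boundary conditions for incompressible Newtonian flows*, arXiv:1207.0707.
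- [BG] D. Breit, A. Gaudin, *Optimal regularity results for the Stokes–Dirichlet problem*, arXiv:2511.19091.
- [BS] D. Breit, S. Schwarzacher, *The Stokes problem with Navier boundary conditions in irregular domains*, arXiv:2502.06433.
- [FMM] E. Fabes, O. Mendez, M. Mitrea, *Boundary layers on Sobolev–Besov spaces and Poisson's equation for the Laplacian in Lipschitz domains*, J. Funct. Anal. 159 (1998).
- [GS] J. Geng, Z. Shen, *Resolvent estimates for the Stokes operator in bounded and exterior $C^1$ domains*, Math. Ann. (2025).
- [GT] F. Gabel, P. Tolksdorf, *The Stokes operator in two-dimensional bounded Lipschitz domains*, arXiv:2204.05867.
- [H] L. Haardt, *$L^p$-extrapolation via non-local decay estimates: theory and applications to the generalized Stokes operator with rough coefficients*, arXiv:2609.10427.
- [JK] D. Jerison, C. Kenig, *The inhomogeneous Dirichlet problem in Lipschitz domains*, J. Funct. Anal. 130 (1995).
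- [KT] P. Kunstmann, P. Tolksdorf, *$H^\infty$-calculus for Stokes operators on rough and on unbounded domains*, arXiv:2509.24501.
- [KW] P. Kunstmann, L. Weis, *New criteria for the $H^\infty$-calculus and the Stokes operator on bounded Lipschitz domains*, J. Evol. Equ. 17 (2017).
- [Li] S. Liang, *Maximal regularity for the Stokes operator in bounded $C^1$ domains*, arXiv:2611.04464.
- [M] D. Mitrea, *Sharp $L^p$-Hodge decompositions for Lipschitz domains in $\mathbb R^2$*, Adv. Differential Equations 7 (2002).
- [MM] M. Mitrea, S. Monniaux, *On the analyticity of the semigroup generated by the Stokes operator with Neumann-type boundary conditions on Lipschitz subdomains of Riemannian manifolds*, Trans. Amer. Math. Soc. 361 (2009).
- [MMW] M. Mitrea, S. Monniaux, M. Wright, *The Stokes operator with Neumann boundary conditions in Lipschitz domains*, J. Math. Sci. 176 (2011).
- [P] J. Prüss, *$H^\infty$-calculus for generalized Stokes operators*, J. Evol. Equ. 18 (2018).
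- [S05] Z. Shen, *Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators*, Ann. Inst. Fourier 55 (2005).
- [S12] Z. Shen, *Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains*, arXiv:1202.3634.
- [S18] Z. Shen, *Periodic Homogenization of Elliptic Systems*, Birkhäuser, 2018.
- [S26] Z. Shen, *Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain*, arXiv:2609.02552.
- [Sb] Y. Shibata, *On the $\mathcal R$-boundedness of solution operators for the Stokes equations with free boundary condition*, Differential Integral Equations 27 (2014).
- [SS] C. Simader, H. Sohr, *A new approach to the Helmholtz decomposition and the Neumann problem in $L^q$-spaces for bounded and exterior domains*, in: Mathematical Problems Relating to the Navier–Stokes Equation, World Scientific, 1992.
- [T18] P. Tolksdorf, *On the $L^p$-theory of the Navier–Stokes equations on three-dimensional bounded Lipschitz domains*, Math. Ann. 371 (2018).
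- [T20] P. Tolksdorf, *The Stokes resolvent problem: optimal pressure estimates and remarks on resolvent estimates in convex domains*, Calc. Var. 59 (2020), 154.
- [W] L. Weis, *Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity*, Math. Ann. 319 (2001).
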